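\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Op}{{\rm Op}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\err}{\mathfrak e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\avg}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

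\title{Fermi acceleration for the linear Schr\"odinger equation on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the circle, the Schr\"odinger equation with a small analytic perturbation of order two, almost periodic in time, is reducible for most frequencies. We prove that in higher dimension stability can fail for every frequency, even when there is only one. On $\T^d$, $d\ge2$, we construct smooth time periodic metrics, arbitrarily close to the flat one, with the following property: for every positive frequency and every smooth bounded time dependent potential, the Sobolev norms grow exponentially for an open and dense set of initial data. For periodic potentials the absolutely continuous Floquet spectrum is the whole circle. For $d\ge3$ we also construct trigonometric polynomial metrics, arbitrarily close to the flat one in any analytic norm, for which Sobolev norms are unbounded at every positive frequency.
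\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two kinds of theorems control the Sobolev norms of solutions of a linear Schr\"odinger equation on a torus with time dependent coefficients. Those of the first kind allow any smooth time dependence and give a bound $\jap t^{\epsilon}$ for all $\epsilon>0$. Such a bound was proved for bounded potentials by Bourgain \cite{Bo99b}, see also \cite{De10,BM}. It was extended to perturbations of any order $m<2$ on flat tori by Bambusi, Langella and Montalto \cite{BLM}, and to perturbations of order two on the circle by Montalto \cite{Mo}.

Those of the second kind concern small perturbations which are recurrent in time. For most frequencies they conjugate the equation to an autonomous one, and so give bounds uniform in time. On the circle the method of \cite{BBM} reaches perturbations of order two \cite{FP,Fe}, and Montalto and Procesi \cite{MP} proved that infinitely many frequencies are allowed if the coefficients are analytic. In higher dimension Eliasson and Kuksin \cite{EK} treated bounded analytic potentials on $\T^d$, and perturbations of order at most $1/2$ are covered on Zoll manifolds \cite{FGN}. As pointed out in \cite{MP}, reducibility in higher dimension is much less understood. The examples of growth in \cite{Bo99a,De14,Ma} use specially chosen frequencies, so they leave room for a stability theorem valid for typical ones.

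Both theories thus stop at the same place, namely perturbations of order two in dimension $d\ge2$. We show that neither extends to this case. We consider
\begin{equation}\label{main}
\ii\partial_tu=H_g(\omega t)u+V(t,x)u,\qquad H_g(\f):=\sum_{i,j=1}^dD_i\,g^{ij}(\f,x)D_j,\qquad x\in\T^d,
\end{equation}
where $\T=\R/2\pi\Z$, $D=-\ii\nabla$ and $\omega>0$, under the following hypotheses.
\begin{itemize}
\item{\bf (H1)} $g$ is a smooth function on $\T\times\T^d$ with values in the real positive definite matrices.
\item{\bf (H2)} $V$ is real, and $t\mapsto V(t,\cdot)$ is bounded and continuous from $\R$ to $C^K(\T^d)$ for every $K$.
\end{itemize}
Let $T:=2\pi/\omega$ and let $U(t,t')$ be the propagator. It is unitary on $L^2$. By the usual energy estimates it is bounded on each $H^s$, uniformly for $|t-t'|\le T$ (see for instance \cite{MR}). Hence Sobolev norms grow at most exponentially. The symbol $\|\cdot\|$ denotes the norm of $L^2$ or the associated operator norm.

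\begin{theorem}[\bf Acceleration]\label{thm1}
Let $d\ge2$, $K\in\N$ and $\e>0$. There exist $g$ satisfying {\bf (H1)} and $\|g-{\rm Id}\|_{C^K}\le\e$, and numbers $\lambda>1$, $\theta>0$, with the following property. Let $\Pi_N$ be the projector onto the Fourier modes
$$
\{k\in\Z^d:\ k_2\ge N,\ |k_1|\le\theta k_2\}.
$$
For every $\omega>0$ and every $V$ satisfying {\bf (H2)} there are an orthogonal projector $R$ on $L^2(\T^d)$ and a constant $C$ such that:
\begin{enumerate}
\item $\|(1-R)\Pi_N\|\le CN^{-1/10}$ for all $N\ge1$. In particular $R$ has infinite rank.
\item Every solution of \eqref{main} with datum $u_0\in L^2$ satisfies
$$
\lim_{n\to+\infty}\|\Pi_{\lambda^n}u(nT)\|=\|Ru_0\|.
$$
\end{enumerate}
\end{theorem}

So almost all the mass of a high frequency datum in the cone has its frequency multiplied by at least $\lambda$ in each period, forever. We state two consequences, for the metric of Theorem \ref{thm1}.

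\begin{corollary}[Exponential growth]\label{cor1}
Let $s>0$, $u_0\in H^s$ and $Ru_0\neq0$. Then for some $c>0$
$$
\|u(t)\|_{H^s}\ge c\,\lambda^{st/T},\qquad\forall t\ge0,
$$
and the orbit is not relatively compact in $L^2$. The condition $Ru_0\ne0$ defines an open and dense subset of $H^s$ and of $C^\infty$.
\end{corollary}

\begin{corollary}[Floquet spectrum]\label{cor2}
If $V$ is $T$-periodic in time, for instance if $V=0$, then the range of $R$ lies in the absolutely continuous subspace of $U(T,0)$. The absolutely continuous spectrum of $U(T,0)$ is the whole unit circle.
\end{corollary}

The metric of Theorem \ref{thm1} is flat during part of the period, so it is not analytic, whereas the coefficients in \cite{MP} are. Our second theorem shows, by a different mechanism, that analyticity does not restore stability. For $r>0$ let $|g|_r:=\sum_{l\in\Z^{1+d}}|\widehat g(l)|e^{r|l|}$.

\begin{theorem}[\bf Analytic instability]\label{thm2}
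Let $d\ge3$ and $r,\e>0$. There is a trigonometric polynomial $g$ satisfying {\bf (H1)} and $|g-{\rm Id}|_r\le\e$ such that, for $V=0$,
$$
\sup_{t\ge0}\|U(t,0)\|_{H^s\to H^s}=\infty\qquad\text{for all }\omega>0\text{ and all }s>0.
$$
For each such $\omega$ and $s$, a residual set of data in $H^s$ has an unbounded orbit in $H^s$.
\end{theorem}

\begin{remark}\rm
Theorem \ref{thm1} shows that the condition $m<2$ in \cite{BLM} and the condition $d=1$ in \cite{Mo} are both necessary. Since $V$ is arbitrary, it cannot be used as a parameter to recover reducibility. It can also absorb the difference between $H_g$ and the Laplace--Beltrami operator on half densities.

A periodic function is almost periodic with any frequency vector whose first component is $\omega$. Hence Theorem \ref{thm2} shows that, for $d\ge3$, no smallness condition in an analytic norm gives the Sobolev stability of \cite{MP}, even for a single vector in $[1,2]^\N$.

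Our metrics are special, and we do not claim that the phenomenon is generic. We leave open the analytic case for $d=2$, and the rate of growth in Theorem \ref{thm2}.
\end{remark}

\noindent{\bf Strategy of the proof.}
At frequency $N$ a particle goes around the torus about $N$ times in one period. So every fixed $\omega$ is adiabatic at high energy, and arithmetic conditions on $\omega$ play no role.

For Theorem \ref{thm1} we take a state whose momentum is almost orthogonal to a lattice vector $q$. We raise a thin wall, depending only on $q\cdot x$, which traps the state. We then shear the flat part of the metric. The trapped state keeps its direction of motion, which forces its momentum to move along $q$. Finally we lower the wall and undo the shear. The momentum has turned by a small angle $\vartheta$ and its length has been multiplied by $1/\cos\vartheta$. A second wall turns it back and gives the same factor again. Meanwhile the aperture of the cone containing the state contracts, so the cycle can be repeated.

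The difficulty is the trapping. A classical particle can sit on top of the rising wall and be lifted with it. We show that a quantum state cannot, by combining a Morawetz inequality with the dispersion of the inverted oscillator. The mass lost in one period is a negative power of $N$, and these losses are summable along the geometric sequence of frequencies.

Analytic walls cannot be switched off. For Theorem \ref{thm2} we instead let two resonances sweep across the state. Each crossing displaces the momentum by the width of the resonance. A third, conserved, momentum allows us to make these widths small compared with $N$. We follow a projector of large rank rather than a single solution, so that the states lingering near a separatrix can be discarded by counting them.

Capture into resonance and the jump of the action at a separatrix are classical, see \cite[Chapter 6]{AKN}. The second mechanism is the phase displacement of accelerator physics \cite{SS}. The idea of obtaining exponential Fermi acceleration by periodically dividing a system is due to Shah, Turaev and Rom-Kedar \cite{STR} in classical mechanics, and to Turaev \cite{Tu} in quantum mechanics. Duca, Joly and Turaev \cite{DJT} proved that a slowly moving wall can approximately permute eigenmodes in finite time. Here the perturbation is small, the frequency is arbitrary and the time is infinite. The logarithmic loss at a hyperbolic point used in Lemma \ref{raise} is well known, see \cite{BZ}.

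\smallskip
Section \ref{sec2} defines the metric of Theorem \ref{thm1}. Section \ref{sec3} contains the one dimensional estimates, and Section \ref{sec4} the propagation over one period. Section \ref{sec5}, which is independent of these, treats the analytic example. The theorems and corollaries are proved in Section \ref{sec6}. Two technical lemmata are in Appendix \ref{app}.

\section{The accelerating metric}\label{sec2}

Fix an even function $B\in C^\infty(\R)$ such that
$$
B(y)=1-y^2\ \text{ for }|y|\le\tfrac12,\qquad B'<0\ \text{ on }(0,1),\qquad B(y)=0\ \text{ for }|y|\ge1.
$$
For $\ell\ge20$ we regard $B$ as a function on $\R/\ell\Z$. Fix also smooth functions $a\ge0$ and $\kappa_1$ on $[0,4]$, vanishing near the endpoints, such that:
\begin{itemize}
\item on $[0,1]$, $\kappa_1=0$ and $a$ is nondecreasing from $0$ to $4$;
\item on $[1,2]$, $a=4$ and $\kappa_1$ goes from $0$ to $1$;
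\item on $[2,3]$, $\kappa_1=1$ and $a$ is nonincreasing from $4$ to $0$;
\item on $[3,4]$, $a=0$ and $\kappa_1$ returns to $0$.
\end{itemize}
Let $Q\in\N$, $\kappa:=\kappa_1/Q$ and $\theta>0$. We view $\R^2$ as the plane of the first two coordinates and set $D'':=(D_3,\dots,D_d)$.

\subsection{The two stages}
A \emph{stage} is given by $q\in\Z^2\setminus\{0\}$ and a unit vector $f\in\R^2$ orthogonal to $q$. With $e:=q/|q|$ and $y:=\ell\,q\cdot x/2\pi\in\R/\ell\Z$, its Hamiltonian is
\begin{equation}\label{stage}
H(t):=\big(e\cdot D-\kappa(t)f\cdot D\big)^2+\big(1+\theta^2a(t)B(y)\big)(f\cdot D)^2+|D''|^2,\qquad t\in[0,4].
\end{equation}
Since $f\cdot D$ commutes with $B(y)$, this operator is in divergence form. It equals $-\Delta$ near $t=0$ and $t=4$.

Let $\tan\vartheta=1/Q$ with $0<\vartheta<\pi/2$, and let $\lambda:=1/\cos\vartheta$. The first stage has $q=e=(1,0)$ and $f=(0,1)$. The second has $q'=(-Q,1)$ and
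\begin{equation}\label{frames}
e'=-\cos\vartheta\,e+\sin\vartheta\,f,\qquad f'=\sin\vartheta\,e+\cos\vartheta\,f.
\end{equation}
The same formulae hold with $(e,f)$ and $(e',f')$ exchanged. We define $H_g(\f)$ by running the first stage for $\f\in[0,\pi]$ and the second for $\f\in[\pi,2\pi]$, each with $d\f=\frac\pi4dt$.

The parameters are chosen in the following order. First $Q$ is so large that the terms containing $\kappa$ have $C^K$ norm at most $\e/2$. Next $\eta\in(0,1/2)$ is so small that
\begin{equation}\label{eta}
(1+\eta)\cos\vartheta\le1,\qquad(1-\eta)(\lambda-2\eta)\ge\sqrt\lambda.
\end{equation}
Then $\ell:=\max\{20,28/(c_0\eta)\}$, where $c_0$ is the constant of Lemma \ref{raise}, which does not depend on $\ell$. Finally $\theta\le\eta$ is so small that $\|g-{\rm Id}\|_{C^K}\le\e$.

\subsection{Reduction to the circle}
In the time variable of a stage, \eqref{main} reads
\begin{equation}\label{stageeq}
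\ii\partial_tu=\frac{\pi}{4\omega}\big(H(t)+V\big)u,
\end{equation}
where $V$ is rescaled and translated in time. The space $L^2(\T^d)$ is the orthogonal sum, over $k_0\in\Z^d/\Z q$, of the \emph{fibres} $\{e^{\ii k_0\cdot x}w(y):w\in L^2(\R/\ell\Z)\}$. The operator $H(t)$ preserves each fibre, and on it $f\cdot D$ is a constant $n$ and $D''$ is constant. For $n>0$ set
$$
\xi:=\theta^{-1}\big(n^{-1}e\cdot D-\kappa(t)\big),\qquad P_t:=\xi^2+a(t)B(y).
$$
Then $H(t)=\theta^2n^2P_t+n^2+|D''|^2$. Moreover $\xi=hD_y-\beta(t)$, where $h:=\ell|q|/(2\pi\theta n)$ and $\beta-\kappa/\theta$ is a constant depending on the fibre. Up to a phase, equation \eqref{stageeq} with $V=0$ becomes
\begin{equation}\label{oned}
\ii\partial_tw=\nu h^{-2}P_tw,\qquad\nu:=\frac\pi{4\omega}\Big(\frac{\ell|q|}{2\pi}\Big)^2.
\end{equation}
We shall use that $[\xi,\psi]=-\ii h\psi'$ for every function $\psi(y)$, and that $\dot P_t=\dot aB-2\theta^{-1}\dot\kappa\,\xi$.

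\section{Averaging on the circle}\label{sec3}

Let $N$ be large, and consider a fibre with $N/4\le n\le4N$, so that $h$ is of order $1/N$. Set
\begin{equation}\label{scales}
\sigma:=N^{-1/10},\qquad\tau:=1/\lceil\sqrt N\,\rceil,\qquad\delta:=(\log N)^{-3}.
\end{equation}
Constants $C$ may depend on $g$, $\omega$ and the bounds in {\bf (H2)}, but not on $N$ or on the fibre. We write $\err$ for any quantity of size $O(\sigma(\log N)^C)$.

Throughout this section $I=[t_0,t_0+\tau]\subset[0,3]$, $a_0:=a(t_0)$ and $E_0\in[1,2]$. The function $w$ solves \eqref{oned} on $I$, has norm one, and $w(t_0)$ belongs to the spectral subspace $|P_{t_0}-E_0|\le\sigma$. We set
$$
\avg X:=\frac1\tau\int_I\langle Xw(t),w(t)\rangle\,dt.
$$

\begin{lemma}\label{ident}
One has $\|\xi w\|\le C$ on $I$. If $\psi,\phi$ are real functions on $\R/\ell\Z$ with $C^3$ norms $O((\log N)^C)$, then
\begin{align}
&\avg{\xi\psi\xi}=\avg{\psi\,(E_0-a_0B)}+\err,\label{id1}\\
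&\avg{\phi'\xi+\xi\phi'}=\err,\label{id2}\\
&\avg{2\xi\phi'\xi-a_0\phi B'}=\err\qquad\text{if }I\subset[0,1].\label{id3}
\end{align}
\end{lemma}

\begin{proof}
Since $\frac d{dt}\langle P_tw,w\rangle\le C(1+\langle P_tw,w\rangle)$, the norms $\|\xi w\|$ and $\|\dot P_tw\|$ are bounded. The function $(P_t-E_0)w$ solves \eqref{oned} with the source $\ii\dot P_tw$, so its norm is at most $\sigma+C\tau$. Now \eqref{id1} follows from
$$
\psi\xi^2+\xi^2\psi=2\xi\psi\xi-h^2\psi'',\qquad a(t)=a_0+O(\tau).
$$
If $X$ does not depend on time, then $\frac d{dt}\langle Xw,w\rangle=\frac\nu h\langle\frac\ii h[P_t,X]w,w\rangle$. Hence
$$
\big|\avg{\tfrac\ii h[P_t,X]}\big|\le Ch\tau^{-1}\sup_I|\langle Xw,w\rangle|.
$$
The choice $X=\phi$ gives \eqref{id2}. On $[0,1]$ the operator $\xi$ does not depend on time. For $X=\frac12(\phi\xi+\xi\phi)$ one has $\frac\ii h[P_t,X]=2\xi\phi'\xi-a\phi B'-\frac{h^2}2\phi'''$, which gives \eqref{id3}.
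\end{proof}

\subsection{Raising the wall}
The next lemma says that the state spends little time on the wall, unless its energy is very close to the top. Even then it spends some time off the wall.

\begin{lemma}\label{raise}
There is $c_0>0$, independent of $\ell$, $\theta$, $Q$ and $\omega$, such that for $N$ large and $I\subset[0,1]$
$$
\avg B\le\Theta(E_0-a_0),\qquad\text{where}\quad\Theta(z):=\frac1{1+c_0\ell\,(z^2+\delta^4)^{1/4}}.
$$
\end{lemma}

\begin{proof}
Let $z:=E_0-a_0\in[-3,2]$ and $m:=\avg{1-B}=1-\avg B$. Fix an even smooth $\rho$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-3/2,3/2]$. By \eqref{id1},
\begin{equation}\label{kin}
\avg{\xi(1-B)\xi}\le2m+\err.
\end{equation}

\smallskip\noindent{\sc Case $|z|\ge\delta^2$.}
Let $s:=\sqrt{|z|}/8\le1/4$. Define an odd periodic function $\phi$ by
$$
\phi'=\rho(y/2)+s^{-1}\rho(y/2s)-\varkappa\,(1-B),
$$
where $\varkappa$ is chosen so that the right hand side has zero mean. Then $0<\varkappa\le12/(\ell-2)<1$. Hence $\phi$ is increasing on $[-1,1]$ and $\phi\ge1$ on $[s,1]$. From \eqref{id3} and \eqref{kin} we obtain
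\begin{equation}\label{mor}
2\avg{\xi\rho(y/2)\xi}+2s^{-1}\avg{\xi\rho(y/2s)\xi}+\avg{a_0|\phi B'|}\le4\varkappa m+\err.
\end{equation}
We cover $[-1,1]$ by three sets.

\emph{The set $Y_1:=\{|y|\le s\}$.} On the support of $\psi=\rho(y/s)$ one has $E_0-a_0B=z+a_0y^2$ and $a_0y^2\le9s^2\le|z|/2$. So $E_0-a_0B$ has constant sign there, and modulus at least $32s^2$. For either sign, \eqref{id1} gives $32s^2\avg{1_{Y_1}}\le\avg{\xi\rho(y/2s)\xi}+\err$.

\emph{The set $Y_2:=\{s\le|y|\le1,\ a_0B\ge1/4\}$.} Here $a_0\ge1/4$ and $B\ge1/16$. Hence $a_0|\phi B'|\ge cs$, with $c>0$ depending only on $B$.

\emph{The set $Y_3:=\{|y|\le1,\ a_0B\le1/4\}$.} The function $\psi=\rho(y)\rho(4a_0B)$ equals $1$ on $Y_3$, and $E_0-a_0B\ge1/2$ on its support. By \eqref{id1}, $\avg{1_{Y_3}}\le2\avg{\xi\rho(y/2)\xi}+\err$.

Inserting these three bounds in \eqref{mor} we find $s\avg B\le C_1m/\ell+\err$, with $C_1$ depending only on $B$. Since $m=1-\avg B$ and $16s\ge(z^2+\delta^4)^{1/4}$, the choice $c_0:=1/(32C_1)$ gives
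$$
\avg B\le\frac1{1+2c_0\ell(z^2+\delta^4)^{1/4}}+\err.
$$
The fraction is smaller than $\Theta(z)$ by at least $\delta/C$, which absorbs $\err$.

\smallskip\noindent{\sc Case $|z|\le\delta^2$.}
Now $1-\Theta(z)\le C\delta$, so it suffices to prove
\begin{equation}\label{obs}
m\ge C^{-1}(\log N)^{-2}.
\end{equation}
Here $a\ge1/4$ on $I$. Let $\chi:=\rho(4y)$ and $v:=\chi w$. On $|y|<1$ a gauge transformation turns $\xi$ into $hD_y$. So $v$ solves, on the line,
$$
\ii\partial_tv=\nu h^{-2}\big(h^2D_y^2+a(t)(1-y^2)\big)v+S,\qquad\|S\|\le C\big(h^{-1}\|\chi'\xi w\|+1\big).
$$
The Hamiltonian is quadratic. Its propagator from $t'$ to $t$ therefore has a kernel of constant modulus $(2\pi h\,Y(t))^{-1/2}$, see \cite[Chapter 4]{Fo}, where
$$
\ddot Y=4\nu^2h^{-2}a(t)Y,\qquad Y(t')=0,\qquad\dot Y(t')=2\nu/h.
$$
By comparison $Y(t)\ge2\sinh(\nu(t-t')/h)$. Take $t-t'=\tau_0:=3\nu^{-1}h\log(1/h)$. Then the propagator, compressed to $|y|\le1/2$, has norm at most $Ch$. The Duhamel formula and the Cauchy--Schwarz inequality give, for $t\in[t_0+\tau_0,t_0+\tau]$,
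$$
\|v(t)\|^2\le C\tau_0^2+C\tau_0h^{-2}\int_{t-\tau_0}^t\|\chi'\xi w\|^2\,dt'.
$$
We average in $t$. Using $\tau_0/\tau=\err$, $(\chi')^2\le C(1-B)$ and \eqref{kin}, we get $\avg{\chi^2}\le C(\log N)^2m+\err$. Since also $1-\chi^2\le16(1-B)$, we conclude that $1\le C(\log N)^2m+\err$. This is \eqref{obs}.
\end{proof}

\subsection{Shearing}
Once the wall is up, the state cannot cross it and its mean velocity vanishes.

\begin{lemma}\label{drag}
If $I\subset[1,2]$, then $|\avg\xi|^2\le\err$.
\end{lemma}

\begin{proof}
Take a smooth $\psi$ supported in $|y|\le1/2$ with $\int\psi=\ell$. On its support $E_0-4B\le-1$, so \eqref{id1} applied to $\psi^2$ gives $\avg{\psi^2}\le\err$. There is a periodic $\phi$ with $\phi'=1-\psi$. By \eqref{id2}, $2\avg\xi=\avg{\psi\xi+\xi\psi}+\err$, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{Propagation over one period}\label{sec4}

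For a stage $(q,f)$ let $\Pi_N^{\rm in}$ and $\Pi_N^{\rm out}$ be the projectors onto the modes
$$
\{f\cdot k\ge N,\ |e\cdot k|\le\theta f\cdot k\},\qquad\{f\cdot k\ge(1-\eta)N,\ |e\cdot k-Q^{-1}f\cdot k|\le(1+\eta)\theta f\cdot k\},
$$
respectively. Let $\mathcal U$ be the propagator of \eqref{stageeq} from $t=0$ to $t=4$.

\begin{proposition}\label{onestage}
$\|(1-\Pi_N^{\rm out})\,\mathcal U\,\Pi_N^{\rm in}\|\le CN^{-1/10}$ for all $N\ge1$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Summing over dyadic blocks, it is enough to consider a smooth solution $u$ of norm one whose datum lies in the range of $\Pi_N^{\rm in}$ and has $N\le f\cdot k\le2N$.

\smallskip\noindent{\sc The barrier.}
Define a continuous function $E$ on $[0,3]$ by $E(0)=1+\eta/4$ and
$$
\dot E=\dot a\,\Theta(E-a)\ \text{ on }[0,1],\qquad\dot E=\eta/4\ \text{ on }[1,2],\qquad\dot E=0\ \text{ on }[2,3].
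$$
On $[0,1]$ the function $z=E-a$ is nonincreasing and takes values in $[-3,2]$. Moreover
$$
\dot E=-\dot z\,\frac{\Theta}{1-\Theta}\le\frac{-\dot z}{c_0\ell\sqrt{|z|}}.
$$
Hence $E(1)-E(0)\le7/(c_0\ell)\le\eta/4$. Thus $1+\eta/4\le E\le1+3\eta/4$ on $[0,3]$.

Set $\cA_t:=P_t-E(t)$ and divide $[0,3]$ into intervals of length $\tau$. Let $I=[t_0,t_0+\tau]$ be one of them, and let $w$ be as in Section \ref{sec3} with $E_0=E(t_0)$. We claim that
\begin{equation}\label{key}
\int_I\langle\dot\cA_tw,w\rangle\,dt\le C\tau^2\sigma^{-2}.
\end{equation}
On $[0,1]$ we have $\dot\cA_t=\dot a\,(B-\Theta(z(t)))$. Replacing $\dot a$ and $z$ by their values at $t_0$ costs $C\tau^2/\delta$, because $|\Theta'|\le C/\delta$. The remaining integral is nonpositive by Lemma \ref{raise}. On $[1,2]$ we have $\dot\cA_t=-2\theta^{-1}\dot\kappa\,\xi-\eta/4$. We freeze $\dot\kappa$ and use Lemma \ref{drag}. On $[2,3]$ we have $\dot\cA_t=\dot aB\le0$. This proves \eqref{key}.

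\smallskip\noindent{\sc The observable.}
Choose a smooth $\chi$ with $\chi=1$ on $(-\infty,-1]$, $\chi=0$ on $[1,\infty)$ and $\chi'=-\chi_1^2$, where $\chi_1\in C_c^\infty(-1,1)$ is real. Choose $\chi_2\in C_c^\infty(1-\eta,3)$ with values in $[0,1]$ and equal to $1$ on $[1,2]$. Put
\begin{equation}\label{FG}
Z:=\chi_2(f\cdot D/N),\qquad F_t:=Z^2\chi(\cA_t/\sigma),\qquad G_t:=Z\chi_1(\cA_t/\sigma)\qquad\text{for }t\in[0,3],
\end{equation}
and $F_t:=F_3$ for $t\in[3,4]$. These operators are defined fibre by fibre, and $F_t$ commutes with $H(t)$. Since $a(0)=a(3)=0$, both $F_0$ and $F_4$ are Fourier multipliers. The bounds on $E$ give
\begin{equation}\label{ends}
F_0u(0)=u(0),\qquad F_4\le\Pi_N^{\rm out}.
\end{equation}
By Lemma \ref{funct}, on $[0,3]$
\begin{equation}\label{dF}
\frac d{dt}\langle F_tu,u\rangle\ge-\sigma^{-1}\langle\dot\cA_tG_tu,G_tu\rangle-CN^{-1}\sigma^{-3}.
\end{equation}
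On $[3,4]$ the same holds without the first term on the right.

On an interval $I$ as above, let $\widetilde w$ solve \eqref{stageeq} with $V=0$ and $\widetilde w(t_0)=G_{t_0}u(t_0)$. By Lemma \ref{funct}, $G_tu$ solves the same equation with a source of norm at most $C\sigma^{-2}$. Hence $\|G_tu-\widetilde w\|\le C\tau\sigma^{-2}$ on $I$. The vectors $\dot\cA_tG_tu$ and $\dot\cA_t\widetilde w$ are bounded, and \eqref{key} applies to the normalized component of $\widetilde w$ in each fibre. Therefore
$$
\int_I\langle\dot\cA_tG_tu,G_tu\rangle\,dt\le C\tau^2\sigma^{-2}.
$$
We sum over the $3/\tau$ intervals and use \eqref{ends}, \eqref{dF} and \eqref{scales}. This gives
$$
\|\Pi_N^{\rm out}u(4)\|^2\ge1-C(\tau+N^{-1})\sigma^{-3}\ge1-CN^{-1/5}.\qedhere
$$
\end{proof}

\begin{proposition}\label{period}
For all $N\ge1$ and $n\in\Z$,
$$
\|(1-\Pi_{\lambda N})\,U((n+1)T,nT)\,\Pi_N\|\le CN^{-1/10}.
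$$
\end{proposition}

\begin{proof}
For the first stage $\Pi_N^{\rm in}=\Pi_N$. Let $k$ be a mode of the corresponding $\Pi_N^{\rm out}$, and write $e\cdot k=\tan\vartheta\,f\cdot k+p$. Then $|p|\le(1+\eta)\theta f\cdot k\le2\eta f\cdot k$. By \eqref{frames},
$$
f'\cdot k=\lambda f\cdot k+p\sin\vartheta,\qquad e'\cdot k=-p\cos\vartheta.
$$
By \eqref{eta} it follows that $f'\cdot k\ge(\lambda-2\eta)f\cdot k\ge\sqrt\lambda N$ and $|e'\cdot k|\le\theta f\cdot k\le\theta f'\cdot k$. So $k$ is a mode of the projector $\Pi^{\rm in}_{\sqrt\lambda N}$ of the second stage. The same computation holds with the two stages exchanged. We conclude by applying Proposition \ref{onestage} twice. The constant does not depend on $n$, because the bounds in {\bf (H2)} are uniform in time.
\end{proof}

\section{The analytic example}\label{sec5}

The notation of this section is independent of that of Sections \ref{sec2}--\ref{sec4}. We use the angle $\f$ as time and call it $t$.

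\subsection{The metric}
Let $Q\ge10$ be an integer, $q_\pm:=(Q,\pm1)$ and $e_2:=(0,1)$. For $k\in\R^2$ let
$$
G_t(k):=\big(k_1-2Q^{-1}\cos t\;k_2\big)^2+k_2^2,\qquad m_\pm(t):=G_t(q_\pm),
$$
and write $G_t(k,k')$ for the associated bilinear form. One has
$$
G_t(e_2,q_\pm)=-2\cos t\pm(1+4Q^{-2}\cos^2t).
$$
Each of these two functions has two simple zeros in $(0,2\pi)$. We order the four zeros as $t_1<t_2<t_3<t_4$. At $t_1,t_2,t_3,t_4$ the vector involved is $q_+,q_-,q_-,q_+$, and the sign $\varsigma$ of the derivative is $+,+,-,-$, respectively.

Since the zeros are simple, there is $c_1>0$ such that the following holds for all small $\tau>0$, with $\theta:=c_1\tau$. If $|k_1|\le\theta k_2$ and $t$ is at distance at least $\tau$ from the zeros of $G_t(e_2,q_\pm)$, then
\begin{equation}\label{nonres}
|G_t(k,q_\pm)|\ge\theta k_2,\qquad\sgn\,G_t(k,q_\pm)=\sgn\,G_t(e_2,q_\pm).
\end{equation}
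Let $\delta:=c_1/(64|q_\pm|)$. Choose positive trigonometric polynomials $\alpha_\pm$ with
\begin{equation}\label{alpha}
\alpha_+(t_1)=\alpha_-(t_3)=2,\qquad\alpha_-(t_2)=\alpha_+(t_4)=1,
\end{equation}
and with derivative $-\delta$ at each of these points. We call the intervals $[t_j-\tau,t_j+\tau]$ \emph{windows}. We fix $\tau$ so small that $\theta\le1$, that the windows are disjoint and contained in $(0,2\pi)$, and that on each window the corresponding $\alpha_\pm$ satisfies
\begin{equation}\label{shrink}
-2\delta\le\dot\alpha_\pm\le-\delta/2.
\end{equation}
For $\mu>0$ define
\begin{equation}\label{anmetric}
H_g(t):=G_t(D_1,D_2)+\Big(1-\mu^2\sum_\pm m_\pm\alpha_\pm^2\big(1+\cos(Qx_1\pm x_2)\big)\Big)D_3^2+\sum_{j\ge4}D_j^2.
\end{equation}
This $g$ is a trigonometric polynomial. Taking first $Q$ large and then $\mu$ small, we get {\bf (H1)} and $|g-{\rm Id}|_r\le\e$.

Let $j_3\in\N$ and $J:=\mu j_3$. On functions $e^{\ii j_3x_3}u(x_1,x_2)$, equation \eqref{main} with $V=0$ becomes, up to a phase,
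\begin{equation}\label{twod}
\ii\omega\partial_tu=\big(G_t(D)+W_++W_-\big)u,\qquad W_\pm:=-J^2m_\pm\alpha_\pm^2\cos(q_\pm\cdot x),\qquad x\in\T^2.
\end{equation}

Fix $\omega>0$ and $M\ge3$. We shall choose $\sigma>0$ small, then $\Lambda$ large, and then $J$ large. We set
$$
N:=J^2/\Lambda.
$$
Constants $C$ may depend on $g,\omega,M$, and constants $C_\sigma$ also on $\sigma$. The symbols $O$ and $o$ refer to the limit $J\to\infty$ and may depend on all the other parameters.

Fix a nonincreasing smooth $\chi_0$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1/8,\infty)$. Define the smoothed balls
$$
\phi_{p,R}(k):=\chi_0\Big(\frac{|k-p|-R}{\theta N}\Big)^2.
$$
They are nondecreasing in $R$, and $|\nabla\phi_{p,R}|=\partial_R\phi_{p,R}$. With $c_*:=2\sqrt2/\pi$ let
$$
p_n:=(N+4c_*Jn)e_2,\qquad\phi_n:=\phi_{p_n,\theta|p_n|/8},\qquad0\le n\le n_*:=\lceil MN/(4c_*J)\rceil.
$$
All the symbols used below are supported within distance $O(J)$ of the support of some $\phi_n$. So they are supported in
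$$
\cK:=\{|k_1|\le\theta k_2/2,\ N/2\le k_2\le3MN\}.
$$
Let $\varrho(t)$ be the evolution under \eqref{twod} of a projector onto finitely many Fourier modes. The goal of this section is the following estimate.

\begin{proposition}\label{drift}
For every $\e'>0$ one can choose $\sigma$ and $\Lambda$ so that, for $J$ large and $0\le n<n_*$,
$$
\Tr\,\varrho(2\pi(n+1))\,\phi_{n+1}(D)\ge\Tr\,\varrho(2\pi n)\,\phi_n(D)-\e'JN.
$$
\end{proposition}

\subsection{Elimination of the non-resonant potential}
We use the Weyl quantization on $\T^2$,
$$
\Op\big(e^{\ii j\cdot x}b(k)\big)e^{\ii k_0\cdot x}:=b(k_0+j/2)\,e^{\ii(k_0+j)\cdot x},
$$
and we denote the trace norm by $\|\cdot\|_1$. On a window we write $q,m,\alpha,W$ for the objects attached to it, and $q',m',\alpha',W'$ for the other ones. We set
$$
y:=q\cdot x,\qquad\zeta:=\frac{G_t(k,q)}{mJ},\qquad\cD:=\partial_t+\omega^{-1}\{G_t+W,\,\cdot\,\},
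$$
where $\{a,b\}:=\nabla_ka\cdot\nabla_xb-\nabla_xa\cdot\nabla_kb$. A real symbol $\Phi(t,x,k)$ supported in $\cK$ is \emph{admissible} if
\begin{equation}\label{adm}
\partial_x^\beta\partial_k^\gamma\Phi=O\big(N^{-|\gamma|}+J^{-|\gamma|}\jap\zeta^{-2}\big)\qquad\text{for all }\beta\text{ and }|\gamma|\le3.
\end{equation}
An operator is \emph{slow} if it is a sum of terms $\Op(e^{\ii j\cdot x}b_j(k))$, with $|j|=O(1)$ and $\partial^\gamma b_j=O(N^{-|\gamma|})$ for all $\gamma$.

\begin{lemma}\label{elim}
On a window $[t',t'']$ there are operators $0\le\widetilde\varrho(t)\le1$ such that, for every admissible $\Phi$,
$$
\Tr\,\varrho\,\Op\Phi\,\Big|_{t'}^{t''}=\int_{t'}^{t''}\Tr\,\widetilde\varrho\,\Op(\cD\Phi)\,dt+O(N).
$$
On an interval between two consecutive windows, $\Tr\,\varrho\,\phi_{p,R}(D)$ varies by $O(N)$.
\end{lemma}

\begin{proof}
Let $\chi(k)$ be a cutoff at scale $N$, equal to $1$ within distance $N/C$ of $\cK$ and supported in $\{|k_1|\le\theta k_2,\ N/4\le k_2\le4MN\}$. By \eqref{nonres} and $J^2=\Lambda N$, the self-adjoint operator
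$$
S:=-\Op\Big(\chi(k)\,\frac{J^2m'\alpha'^2\sin(q'\cdot x)}{2G_t(k,q')}\Big)
$$
and its time derivative are slow. Moreover $\ii[S,G_t(D)]=-\Op(\chi W')$, since the Weyl calculus is exact for quadratic symbols. The commutator of two slow operators is $N^{-1}$ times a slow one. So $[S,W_\pm]$ and $[S,\Op(\chi W')]$ are slow.

By Taylor's formula, $\widetilde\varrho:=e^{\ii S}\varrho e^{-\ii S}$ evolves under the Hamiltonian
$$
G_t(D)+W+\Op((1-\chi)W')+\int_0^1e^{\ii sS}A_se^{-\ii sS}\,ds,
$$
where $A_s$ is slow, uniformly in $s$. By Lemma \ref{trace}-$(ii)$, $\|[A_s,\Op\Phi]\|_1$ and $\|[S,\Op\Phi]\|_1$ are $O(N)$. The second bound shows that conjugation by $e^{\pm\ii sS}$ changes $\Op\Phi$ by $O(N)$ in trace norm. Hence the commutator of $\Op\Phi$ with the integral is $O(N)$ in trace norm, and $\Tr\,\widetilde\varrho\,\Op\Phi=\Tr\,\varrho\,\Op\Phi+O(N)$.

In the commutator with $\Op((1-\chi)W')$ only the harmonics of $\Phi$ of order at least $N/C$ contribute. So this commutator is $O(1)$ in trace norm. Lemma \ref{trace}-$(iii)$ now gives the first claim.

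Between the windows \eqref{nonres} holds for both vectors. We remove both potentials in the same way, and $\phi_{p,R}(D)$ commutes with $G_t(D)$.
\end{proof}

\subsection{An adiabatic invariant}
We work on a window. The resonant motion is that of the pendulum
$$
\cE:=\zeta^2-\alpha^2(1+\cos y),\qquad X:=2\zeta\partial_y-\partial_y\cE\,\partial_\zeta,
$$
whose separatrix is $\cE=0$. Put
$$
b:=\partial_t\big(G_t(k,q)/m\big),\qquad F:=-\frac{\omega b}{mJ^2}.
$$
Both are linear in $k$ and vanish at $k=q$. So they Poisson commute with $G_t+W$, and so does $k-J\zeta q$. On $\cK$ we have $|b|\le CN$ and $|F|+|\partial_tF|\le C/\Lambda$. A direct computation gives
\begin{equation}\label{flow}
\cD y=\frac{mJ}\omega\,2\zeta,\qquad\cD\zeta=-\frac{mJ}\omega(\partial_y\cE+F),\qquad\cD(k-J\zeta q)=-bq.
\end{equation}

For $\cE>0$ let
$$
I:=\sgn(\zeta)\Big(\frac1{2\pi}\int_{-\pi}^\pi\sqrt{\cE+\alpha^2(1+\cos y')}\,dy'-c_*\alpha\Big),
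$$
and let $I:=0$ for $\cE\le0$. The constant $c_*$ makes $I$ continuous. Choose an odd smooth $f$ which vanishes near $0$, has $|f'|\le3$, and satisfies $f(v)=v$ for $|v|\ge\sigma$. Then $\Psi_0:=f(I)$ is smooth and $X\Psi_0=0$.

On an orbit with $\cE>0$, the element of time is $dy/(2|\zeta|)$ and
$$
\partial_\zeta I=2|\zeta|\cdot\frac1{2\pi}\int_{-\pi}^{\pi}\frac{dy'}{2|\zeta(y')|}.
$$
So the time average of $\partial_\zeta I$ is $1$. Hence there is a smooth $\Psi_1$, vanishing at $y=0$ and near $\{\cE\le0\}$, such that
$$
X\Psi_1=\partial_\zeta\Psi_0-f'(I).
$$
For large $|\zeta|$, the functions $\Psi_0-\zeta+\sgn(\zeta)c_*\alpha$ and $\Psi_1$ are analytic in $1/\zeta$. They vanish at $1/\zeta=0$, to first and third order respectively. Define
$$
\Psi:=\Psi_0+F\Psi_1,\qquad K:=k+J(\Psi-\zeta)q.
$$
Then $X\Psi-F\partial_\zeta\Psi=-F(f'(I)+F\partial_\zeta\Psi_1)$, and \eqref{flow} yields
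\begin{equation}\label{DK}
\cD K=bq\,\big(f'(I)-1+F\partial_\zeta\Psi_1\big)+Jq\,\Psi_t.
\end{equation}
Here $\Psi_t$ is the derivative in $t$ at fixed $y$, $\zeta$ and $k$. On $\cK$, and with all derivatives in $y$,
\begin{equation}\label{far}
K=k-\sgn(\zeta)c_*\alpha Jq+O(J\jap\zeta^{-1}),\qquad\Psi_t=-\sgn(\zeta)c_*\dot\alpha+O(\jap\zeta^{-1}).
\end{equation}

We also need to discard the inside of the separatrix. Choose a smooth $\chi_3$ with $\chi_3=0$ on $(-\infty,-2]$, $\chi_3=1$ on $[-1,\infty)$ and $\chi_3'=\chi_4^2$, where $\chi_4$ is smooth and real. Put
$$
\Xi:=\chi_3\big((\cE+Fy)/\sigma\big),\qquad y\in[-\pi,\pi].
$$
Let $\Lambda$ be so large that $\pi|F|\le\sigma/2$ on $\cK$. Then $\Xi=1$ where $\cE\ge-\sigma/2$, so $\Xi$ is smooth and periodic in $y$. Also $\Xi=0$ where $\cE\le-3\sigma$. Since $X-F\partial_\zeta$ annihilates $\cE+Fy$,
\begin{equation}\label{DXi}
\cD\Xi=\sigma^{-1}\chi_4\big((\cE+Fy)/\sigma\big)^2\,\big(-2\alpha\dot\alpha(1+\cos y)+y\,\partial_tF\big).
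\end{equation}
Where $\chi_4\ne0$ we have $\alpha^2(1+\cos y)\ge\sigma/2$. By \eqref{shrink}, for $\Lambda$ large the last factor in \eqref{DXi} is at least $\sigma/C$ there. This is where we use that the resonance shrinks while it crosses the state.

\subsection{Crossing a resonance}
\begin{lemma}\label{cross}
Consider a window $[t',t'']$ centred at $t_j$. Let $p=p_n+O(J)$ and $R=\theta|p_n|/8+O(J)$, and put
$$
\bar p:=p+2\varsigma c_*\alpha(t_j)Jq,\qquad\bar R:=R+8c_*\delta\tau J|q|.
$$
Then
$$
\Tr\,\varrho(t'')\phi_{\bar p,\bar R}(D)\ge\Tr\,\varrho(t')\phi_{p,R}(D)-\big(C\sigma^{1/4}+C_\sigma\Lambda^{-1}+o(1)\big)JN.
$$
\end{lemma}

\begin{proof}
Let $v:=2c_*\delta J|q|$ and $R(t):=R+v(t-t'+\tau)$. Write $\phi:=\phi_{(p+\bar p)/2,R(t)}$, and take
$$
\Phi:=\Xi\,\phi(K).
$$
The function $\Psi-\zeta$ is bounded, and its derivatives in $\zeta$ and $F$ are $O(\jap\zeta^{-2})$. The function $1-\Xi$ is supported in $|\zeta|\le C$. So $\Phi$ is admissible.

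At $t'$ and $t''$, \eqref{nonres} shows that on $\cK$ one has $|\zeta|\ge N/(CJ)$, with $\sgn\,\zeta=-\varsigma$ and $\sgn\,\zeta=\varsigma$ respectively. There $\Xi=1$, and the remainder for $K$ in \eqref{far} is $O(1)$. This remainder changes $\Op\Phi$ by $O(N)$ in trace norm, by Lemma \ref{trace}-$(i)$. Moreover $c_*J|q|\,|\alpha(t_j\pm\tau)-\alpha(t_j)|\le v\tau$ by \eqref{shrink}. Hence, up to $O(N)$ in trace norm,
$$
\Op\Phi(t')\ge\phi_{p,R}(D),\qquad\Op\Phi(t'')\le\phi_{\bar p,\bar R}(D).
$$
By Lemma \ref{elim} it remains to bound $\Tr\,\widetilde\varrho\,\Op(\cD\Phi)$ from below. By \eqref{DK}, $\cD\Phi=r_1+r_2+r_3+r_4$, where
\begin{align*}
r_1&:=\phi(K)\,\cD\Xi,& r_2&:=\Xi\,b\,(f'(I)-1)\,q\cdot\nabla\phi(K),\\
r_3&:=\Xi\,bF\,\partial_\zeta\Psi_1\,q\cdot\nabla\phi(K),& r_4&:=\Xi\,\big(v\,\partial_R\phi(K)+J\Psi_t\,q\cdot\nabla\phi(K)\big).
\end{align*}

By \eqref{DXi}, $r_1$ is the square of an admissible symbol supported in $|\zeta|\le C$. By Lemma \ref{trace}-$(iv)$, $\Op\,r_1$ is nonnegative up to $O(N)$ in trace norm.

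We have $|r_2|\le C$, and $r_2$ is supported in $|\cE|\le C\sigma$. For each $y$ this confines $\zeta$ to at most two intervals, of total length at most $C\sqrt\sigma$. By Parseval's identity, the squared Hilbert--Schmidt norm of $\Op\,r_2$ is at most $C\sqrt\sigma JN$. Up to $O(1)$ in trace norm, this operator acts only on the modes with $|\zeta|\le C$ and $|k|\le CN$. There are at most $CJN$ of them. Hence $\|\Op\,r_2\|_1\le C\sigma^{1/4}JN+O(1)$.

The symbol $r_3$ and its first three derivatives in $x$ are bounded by $C_\sigma\Lambda^{-1}\jap\zeta^{-2}$. By Lemma \ref{trace}-$(i)$, $\|\Op\,r_3\|_1\le C_\sigma\Lambda^{-1}JN$.

Finally, by \eqref{far}, with all derivatives in $x$,
$$
r_4=\big[v\,\partial_R\phi(k)-\sgn(\zeta)c_*\dot\alpha J\,q\cdot\nabla\phi(k)\big]+O\big(J^2N^{-2}+JN^{-1}\jap\zeta^{-1}\big).
$$
The bracket does not depend on $x$, and it is nonnegative by \eqref{shrink} and the choice of $v$. The remainder contributes $O(J^2\log N)=o(JN)$ in trace norm. Since $0\le\widetilde\varrho\le1$, the lemma follows.
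\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
We apply Lemma \ref{cross} on the four windows and Lemma \ref{elim} on the rest of the period. By \eqref{alpha} the centre moves by
$$
2c_*J\,(2q_++q_--2q_--q_+)=4c_*Je_2=p_{n+1}-p_n.
$$
The radius increases by $32c_*\delta\tau J|q_\pm|=\theta c_*J/2=\theta(|p_{n+1}|-|p_n|)/8$. So the ball $\phi_n$ becomes $\phi_{n+1}$. It remains to choose $\sigma$, $\Lambda$ and $J$, in this order.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and of the corollaries}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $R_n:=U(nT,0)^*\,\Pi_{\lambda^n}\,U(nT,0)$. By Proposition \ref{period},
$$
\|(1-R_{n+1})R_n\|\le C\lambda^{-n/10}.
$$
From the identity $(1-R_m)R_n=(1-R_m)R_{m-1}R_n+(1-R_m)(1-R_{m-1})R_n$ we get, by induction,
\begin{equation}\label{mono}
\|(1-R_m)R_n\|\le\epsilon_n:=C'\lambda^{-n/10}\qquad\text{for all }m\ge n.
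\end{equation}
Let $\|u\|=1$. Then $\|R_nu\|\le\|R_mu\|+\epsilon_n$ for $m\ge n$, so the sequence $\|R_nu\|$ converges. Also $\langle R_mu,R_nu\rangle=\|R_nu\|^2+O(\epsilon_n)$, and hence
$$
\|R_mu-R_nu\|^2=\|R_mu\|^2-\|R_nu\|^2+O(\epsilon_n).
$$
So $R_n$ converges strongly to an orthogonal projector $R$, which proves (2). The argument which gave \eqref{mono} also gives
$$
\|(1-\Pi_{\lambda^nN})\,U(nT,0)\,\Pi_N\|\le CN^{-1/10}\qquad\text{for all }n\ge0.
$$
Since $\Pi_{\lambda^nN}\le\Pi_{\lambda^n}$ for $N\ge1$, letting $n\to\infty$ proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By (2), $\|u(nT)\|_{H^s}\ge\frac12\lambda^{ns}\|Ru_0\|$ for large $n$. The bound at the other times follows from the local boundedness of the propagator on $H^s$ and the conservation of the $L^2$ norm. The projectors $\Pi_{\lambda^n}$ tend to zero uniformly on compact subsets of $L^2$, so the orbit is not relatively compact. Finally, the kernel of $R$ is a closed subspace, and by (1) it does not contain $e^{\ii Nx_2}$ for large $N$.
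\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $\cM:=U(T,0)$, so that $R_n=\cM^{-n}\Pi_{\lambda^n}\cM^n$. Fix $n$ and a unit vector $u\in H^1$ in the range of $R_n$. For $m\ge n$ put $v_m:=R_mR_{m-1}\cdots R_nu$. Then $\|v_{m+1}-v_m\|\le C\lambda^{-m/10}$, so $v_m$ converges to a vector $v$ with
$$
\|v-v_m\|\le\epsilon_m,\qquad\|(1-R_m)v\|\le\epsilon_m,\qquad\|v-u\|\le\epsilon_n.
$$
Since $\cM^{\pm1}$ are bounded on $H^1$, we have $\|v_m\|_{H^1}\le C_2^m\|u\|_{H^1}$ for some $C_2>1$. Therefore, for $j,m\ge n$,
$$
|\langle\cM^jv,v\rangle|\le\|(1-R_j)v\|+\|\Pi_{\lambda^j}v\|\le\epsilon_j+\epsilon_m+C_2^m\lambda^{-j}\|u\|_{H^1}.
$$
Taking $m=\lfloor cj\rfloor$ with $c>0$ small, we see that the left hand side decays exponentially in $j$. So the spectral measure of $v$ has a real analytic density. For large $n$ we have $v\ne0$, and this density has at most finitely many zeros. Hence the absolutely continuous spectrum is the whole circle.

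Every unit vector in the range of $R$ is a limit of such vectors $u$ as $n\to\infty$, and hence of such vectors $v$. So it belongs to the absolutely continuous subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the metric \eqref{anmetric} and fix $\omega>0$ and $M\ge3$. Let $\varrho(0)$ be the projector onto the modes $|k-Ne_2|\le\theta N/8$. Its rank $L$ is at least $N^2/C$, and $\Tr\,\varrho(0)\phi_0(D)=L$. Since $n_*J\le CN$, Proposition \ref{drift} with $\e'$ small gives
$$
\Tr\,\varrho(2\pi n_*)\,\phi_{n_*}(D)\ge L-n_*\e'JN\ge L/2.
$$
The function $\phi_{n_*}$ is supported in $|k|\ge MN/2$. So for one of the $L$ initial plane waves, at least half of the mass lies in $|k|\ge MN/2$ after $n_*$ periods.

Since $j_3=O(\sqrt N)$, the corresponding datum on $\T^d$, normalized in $L^2$, has $H^s$ norm at most $(3N)^s$. Thus
$$
\|U(n_*T,0)\|_{H^s\to H^s}\ge2^{-1/2}(M/6)^s.
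$$
As $M$ is arbitrary, the first claim follows. The second follows from the Banach--Steinhaus theorem.
\end{proof}

\appendix
\section{Technical lemmata}\label{app}

The first lemma uses the notation of Section \ref{sec4}.

\begin{lemma}\label{funct}
The operators \eqref{FG} satisfy
$$
\|\dot G_t\|\le C\sigma^{-2},\qquad\|\dot F_t+\sigma^{-1}G_t\dot\cA_tG_t\|\le CN^{-1}\sigma^{-3},\qquad\|[V,F_t]\|\le CN^{-1}\sigma^{-2}.
$$
\end{lemma}

\begin{proof}
Since $\cA_t\ge-2$, we may cut off $\chi(\cdot/\sigma)$ smoothly on $[-4,-3]$. Let $\psi$ be the resulting function, or $\chi_1(\cdot/\sigma)$. The Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS}, with an almost analytic extension supported in $|{\rm Im}\,z|\le\sigma$, gives
$$
\psi(\cA)=\int(\cA-z)^{-1}d\mu(z),\qquad\int|{\rm Im}\,z|^{-j}\,d|\mu|\le C\sigma^{-j}\quad\text{for }j\le3,
$$
where $\mu$ is supported in a fixed compact set. Write $\mathsf R:=(\cA_t-z)^{-1}$. On the fibres where $Z\ne0$,
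$$
\|(P_t+1)\mathsf R\|\le C|{\rm Im}\,z|^{-1},\qquad\|\dot\cA_t(P_t+1)^{-1}\|\le C,\qquad\|[\cA_t,\dot\cA_t](P_t+1)^{-1}\|\le CN^{-1}.
$$
Now $\partial_t\psi(\cA_t)=-\int\mathsf R\dot\cA_t\mathsf R\,d\mu$, which gives the first bound. Next, $\psi'(\cA_t)=-\int\mathsf R^2d\mu$ and $[\dot\cA_t,\mathsf R]=\mathsf R[\cA_t,\dot\cA_t]\mathsf R$. Hence
$$
\|\partial_t\psi(\cA_t)-\psi'(\cA_t)\dot\cA_t\|\le CN^{-1}\sigma^{-3},\qquad\|[\dot\cA_t,\psi(\cA_t)]\|\le CN^{-1}\sigma^{-2}.
$$
Together with $\chi'=-\chi_1^2$, these give the second bound.

For $j\in\Z^d$, the operator $e^{-\ii j\cdot x}F_te^{\ii j\cdot x}$ is obtained from $F_t$ by replacing $D$ with $D+j$. Suppose that $|j|\le N/10$. Then only fibres with $N/4\le n\le4N$ are involved. On them $Z$ changes by at most $C|j|/N$, and $\xi$ changes by a Fourier multiplier bounded by $C|j|N^{-1}(1+|\xi|)$. So $P_t$ changes by an operator $P'$ with $\|P'(P_t+1)^{-1}\|\le C|j|/N$. The resolvent identity gives
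$$
\|[e^{\ii j\cdot x},F_t]\|\le C|j|N^{-1}\sigma^{-2}.
$$
For $|j|>N/10$ this bound is trivial. We conclude by summing over the Fourier series of $V$.
\end{proof}

The second lemma uses the notation of Section \ref{sec5}.

\begin{lemma}\label{trace}
Let $\Phi$ be admissible.
\begin{itemize}
\item[$(i)$] Let $r$ be supported in $|k|\le CN$. If $r$ and its first three derivatives in $x$ are bounded by $1$, by $\jap\zeta^{-1}$ or by $\jap\zeta^{-2}$, then $\|\Op\,r\|_1$ is at most $CN^2$, $CJN\log N$ or $CJN$, respectively.
\item[$(ii)$] If $A$ is slow, then $\|[A,\Op\Phi]\|_1=O(N)$.
\item[$(iii)$] $\|\,\ii[G_t(D)+W,\Op\Phi]-\Op\{G_t+W,\Phi\}\|_1=O(N)$.
\item[$(iv)$] If $\Phi$ is supported in $|\zeta|\le C$, then $\|\Op(\Phi^2)-(\Op\Phi)^2\|_1=O(N)$.
\end{itemize}
\end{lemma}

\begin{proof}
The trace norm of a matrix is at most the sum of the moduli of its entries. So
$$
\|\Op\,r\|_1\le C\sum_{k\in\frac12\Z^2}\|r(\cdot,k)\|_{C^3}.
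$$
The number of points $k\in\frac12\Z^2$ with $|k|\le CN$ and $\zeta$ in a given unit interval is at most $CJN$. This proves $(i)$.

For the other items we use the exact formula
$$
\Op\big(e^{\ii j\cdot x}a(k)\big)\,\Op\big(e^{\ii l\cdot x}b(k)\big)=\Op\big(e^{\ii(j+l)\cdot x}\,a(k+l/2)\,b(k-j/2)\big)
$$
and Taylor's formula. The sums over the harmonics converge, because \eqref{adm} holds for all $\beta$ and a shift of $k$ by $l$ changes $\zeta$ by $O(|l|/J)$.

In $(ii)$ the terms of order zero cancel, and the remainder is $O(N^{-1}+J^{-1}\jap\zeta^{-2})$. In $(iii)$ there is no remainder for $G_t$. For $W$ the symbol of the commutator is a central difference, so the remainder involves three derivatives in $k$ and is $O(J^2N^{-3}+J^{-1}\jap\zeta^{-2})$. In $(iv)$ the remainder is $O(J^{-1}\jap\zeta^{-2})$. In each case the count made in $(i)$ gives $O(N)$.
\end{proof}

\end{document}
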